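\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{condition}[theorem]{Condition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand\E{\mathbb E}
\renewcommand\P{\mathbb P}
\newcommand\Var{\operatorname{Var}}
\newcommand\Cov{\operatorname{Cov}}
\newcommand\eps{\varepsilon}
\newcommand\ii{\mathrm i}
\newcommand\bp{\mathbf p}
\newcommand\bn{\mathbf n}
\newcommand\norm[1]{\lVert#1\rVert}

\title{The number of loops in a random meandric system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A meandric system of size $n$ consists of two noncrossing pairings of $2n$ points on a line, one drawn above the line and one below. In a uniformly random system, the number of loops is known to satisfy a law of large numbers, and the number of loops of a fixed shape is known to be asymptotically normal.

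We show that the total number of loops is asymptotically normal, with variance asymptotic to a positive multiple of $n$. We also obtain convergence of all moments and a local limit theorem with a polynomial error bound. More generally, these results hold for the number of blocks in the join of two random noncrossing partitions with given, bounded, block sizes.

The proof represents the partitions by random cyclic words. We add a boundary term that makes the number of loops almost additive, and control the error by a known distance estimate for the mated-CRT map.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

Take two independent uniformly random noncrossing pairings of $2n$ points on a line, and draw one by arcs above the line and the other by arcs below it. The arcs form a family of disjoint loops, called a \emph{meandric system}. Let $L_n$ be the number of loops. Goulden, Nica and Puder \cite{GNP} and Kargin \cite{Kargin} showed that $\E L_n$ has order $n$, and F\'eray and Th\'evenin \cite{FT} proved that $L_n/n$ converges in probability to a constant. Janson and Th\'evenin \cite{JT} then proved a central limit theorem for the number of loops of any one fixed shape. This leaves open the fluctuations of $L_n$ itself; as far as we know, even the order of its variance has not been determined. In the present paper we show that the variance is asymptotically linear and that $L_n$ is asymptotically normal.

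Meandric systems with a single loop are the classical meanders, whose enumeration is a well-known unsolved problem. The generating function of $L_n$ is, up to normalization, the meander polynomial of the physics literature on folding \cite{DGG}. Furthermore, $n-L_n$ is distributed as the distance between two random elements of the lattice of noncrossing partitions \cite{GNP}. For results and conjectures on the large loops, see Borga, Gwynne and Park \cite{BGP}.

The paper is organized as follows. In Section \ref{Sback} we encode two noncrossing partitions with given block sizes by one random cyclic word. The main results are stated in Section \ref{Smain}. Theorem \ref{Tloops} gives the asymptotic mean and variance of $L_n$, together with global and local limit theorems with error bounds. It is a special case of Theorem \ref{Tjoin}, on the join of two partitions with given block sizes.

The proof occupies the next three sections. Section \ref{Smixed} shows that, in the part of the system lying over an interval, few components have loose ends both above and below the line. Section \ref{Sseam} uses this to show that the number of loops created by joining two intervals is, up to a small error, proportional to the number of new arcs. The proof is completed in Section \ref{Sproof}, and Section \ref{Sapp} contains the application to distances between noncrossing partitions. Appendix \ref{App} proves a limit theorem that we need for almost additive functions of a word drawn without replacement.

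We end by comparing our method with earlier ones. The framework comes from the work of Berzunza Ojeda, Holmgren and Janson \cite{BHJ} on large fringe trees. They regard a tree with given degrees as a uniformly random cyclic arrangement of these degrees, so that its substructures become factors of an exchangeable word. They treat the dependence caused by drawing without replacement by the conditioning method of Erd\H os and R\'enyi \cite{ER} and Fourier inversion. We use both ideas, and also the conditional binomial argument of Cai and Devroye \cite{CD}; see \cite[Section 3.3]{BHJ}.

The high factorial moments used in \cite{BHJ,JT} do not seem tractable for $L_n$, since loops may be arbitrarily large and nested. We instead halve the word repeatedly, a classical device used for example by Le Gall \cite{LeGall} for the range of a random walk. The difficulty is that halving a word of length $\ell$ destroys on the order of $\ell^{1/2}$ loops, which is as much as the fluctuations that we want to study. The main new step is to cancel this error by a boundary term. To bound the remainder we use a distance estimate for the mated-CRT map, due to Gwynne, Holden and Sun \cite{GHS} and Gwynne and Pfeffer \cite{GP}. The transfer of such estimates to discrete models by strong approximation goes back to \cite{GHS2}, and was applied to meandric systems in \cite{BGP}.

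\section{Background and notation}\label{Sback}

\subsection{General notation}\label{SSnot}

We write $[N]:=\{1,\dots,N\}$, and $\norm{\cdot}_q$ for the $L^q$ norm. Throughout, $q\ge2$ may be arbitrarily large and $\eps>0$ arbitrarily small. The positive constants $C$ and $c$, and those implicit in $O(\cdot)$, may change from line to line. They depend only on the number $\eta$ in Condition \ref{Cond} below, and on $q$, $\eps$ and the order of a moment when these occur.

We use Rosenthal's inequality: if $\xi_i$ are independent with mean zero, then
\begin{equation}\label{ros}
\Bigl\lVert\sum_i\xi_i\Bigr\rVert_q
\le C\Bigl(\sum_i\E\xi_i^2\Bigr)^{1/2}+C\Bigl(\sum_i\E|\xi_i|^q\Bigr)^{1/q}
\le C\Bigl(\sum_i\norm{\xi_i}_q^2\Bigr)^{1/2}.
\end{equation}

To \emph{halve} an interval of $\ell$ integers, we split it into two intervals whose lengths differ by at most 1, and repeat this until only singletons remain. The original interval is generation 0. Generation $j$ consists of at most $2^j$ disjoint intervals, of lengths $\lfloor \ell/2^j\rfloor$ or $\lceil\ell/2^j\rceil$. Intervals are split only in the generations with $2^j<\ell$.

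\subsection{Noncrossing partitions with given block sizes}

A partition $\pi$ of $[N]$ is \emph{noncrossing} if there are no $i<j<k<l$ with $i,k$ in one block and $j,l$ in another. Let $|\pi|$ be its number of blocks. Its \emph{block statistic} is $\bn=(n(i))_{i\ge0}$, where $n(i)$ is the number of blocks of size $i$ for $i\ge1$, and $n(0):=N-|\pi|$. Thus $p_i:=n(i)/N$ defines a probability distribution $\bp$ with mean exactly 1.

Given two block statistics $\bn^+$ and $\bn^-$ for the same $N$, let $\pi^+$ and $\pi^-$ be independent uniformly random noncrossing partitions with these statistics. Their \emph{join} $\pi^+\vee\pi^-$ is the finest partition that is coarser than both; it need not be noncrossing. We fix $\eta>0$ and assume the following.

\begin{condition}\label{Cond}
For both signs, $p_0^\pm>0$, and every nonzero $p_i^\pm$ is at least $\eta$.
\end{condition}

It follows that all blocks have size at most $D:=\lfloor1/\eta\rfloor$, and that $\bp^\pm$ has variance at least $\eta$.

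\subsection{Partitions and cyclic words}

A \emph{letter} is a pair $(d^+,d^-)$ of nonnegative integers, and a \emph{word} $w=w_1\cdots w_\ell$ is a sequence of letters $w_i=(d_i^+,d_i^-)$. For an interval $I$ of positions, let $w[I]$ be the corresponding \emph{factor} of $w$, and write $w(s,t]:=w_{s+1}\cdots w_t$. Let
\[
S_t^\pm:=\sum_{i=1}^t(d_i^\pm-1),\qquad 0\le t\le\ell.
\]

We give position $i$ exactly $|d_i^+-1|$ \emph{upper half-edges}. They point to the right if $d_i^+\ge2$, and to the left if $d_i^+=0$. Read the word from left to right, and put the right-pointing half-edges on a stack. When a left-pointing half-edge is met and the stack is nonempty, remove the top half-edge from the stack and join the two into an \emph{upper arc}. \emph{Lower arcs} are defined in the same way from the $d_i^-$.

Let $G(w)$ be the multigraph on $[\ell]$ formed by all arcs. The half-edges that remain unjoined are its \emph{stubs}. A component is \emph{closed} if it has no stub. Let $u^+(w)$ and $u^-(w)$ be the numbers of upper and lower stubs. The construction has the following properties, for each sign.
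\begin{itemize}
\item[(W1)] $G(w[I])$ is the subgraph of $G(w)$ induced by $I$. Hence the stubs of $w[I]$ are the stubs of $w$ in $I$, together with the ends in $I$ of the arcs that leave $I$.
\item[(W2)] There are $-\min_tS_t^\pm$ left stubs and $S_\ell^\pm-\min_tS^\pm_t$ right stubs. Consequently,
\begin{equation}\label{u}
u^\pm(w(i,j])=S_i^\pm+S_j^\pm-2\min_{i\le t\le j}S_t^\pm.
\end{equation}
\item[(W3)] In a concatenation $vw$, the $k$th right stub of $v$, counted from the top of the stack, is joined to the $k$th left stub of $w$, whenever both exist. These are the only new arcs.
\end{itemize}

A word $w$ of length $N$ is \emph{balanced} if $S_N^+=S_N^-=0$. In this case we may join its right stubs to its own left stubs by the rule in (W3). This gives a graph $\widehat G(w)$ without stubs. Its arcs are those of the periodic word $\cdots ww\cdots$, taken modulo $N$, so the construction commutes with cyclic shifts. Let $\pi^+(w)$ and $\pi^-(w)$ be the partitions of $[N]$ into the components formed by the upper and by the lower arcs of $\widehat G(w)$. The components of $\widehat G(w)$ are then the blocks of $\pi^+(w)\vee\pi^-(w)$.

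The next lemma is the analogue of the cyclic construction in \cite[Section 2]{BHJ}.

\begin{lemma}\label{Lcyc}
Let $(d_i^+)_{i=1}^N$ be a uniformly random sequence with $n^+(k)$ entries equal to $k$, for every $k\ge0$. Then $\pi^+(w)$ is a uniformly random noncrossing partition with block statistic $\bn^+$.
\end{lemma}

\begin{proof}
Encode a noncrossing partition by writing the size of each block at its first element, and 0 elsewhere. This is the standard bijection onto the sequences without stubs, and its inverse is the construction above. (Appending a 0 gives the depth-first degree sequence of a plane tree.)

Every sequence with $S_N^+=0$ has a cyclic shift without stubs, obtained by starting at a minimum of $S^+$. Hence $\pi^+(w)$ is noncrossing and has statistic $\bn^+$. Moreover, the sequences that yield a given $\pi$ are precisely those obtained by encoding $\pi$ cyclically, starting from one of the $N$ gaps between consecutive points. Two gaps give the same sequence if and only if no block meets both cyclic intervals between them. The resulting classes of gaps are the blocks of the Kreweras complement of $\pi$, and there are $N+1-|\pi|$ of them \cite{Kreweras}. This number depends only on $\bn^+$.
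\end{proof}

\subsection{Independent letters}\label{SSiid}

Except in the statements in Sections \ref{Smain} and \ref{Sapp}, $\P$ and $\E$ refer to words whose letters are independent with distribution $\bp^+\times\bp^-$. We call these \emph{random words}; they may have any length.

Let $V(w)\in\mathbb Z^\nu$ list the numbers $\#\{i:d_i^\pm=k\}$, for both signs and all $k\ge1$ with $p_k^\pm>0$. Thus $\nu\le2D$. Let $\P^*$ be the distribution of a random word of length $N$ conditioned on $V=\E V$, and define $\E^*$ and $\norm{\cdot}_q^*$ accordingly. By Lemma \ref{Lcyc}, $(\pi^+(w),\pi^-(w))$ has under $\P^*$ the distribution of $(\pi^+,\pi^-)$.

Stirling's formula gives $\P(V=\E V)\ge cN^{-\nu/2}$. Hence $\norm\xi_q^*\le CN^{\nu/(2q')}\norm\xi_{q'}$ for every $q'\ge q$, and thus
\begin{equation}\label{transfer}
\norm\xi_q=O(a)\text{ for every }q
\quad\Longrightarrow\quad
\norm\xi_q^*=O(N^\eps a)\text{ for every $q$ and $\eps$}.
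\end{equation}

\section{The number of loops and the number of blocks}\label{Smain}

Let $L_{n,k}$ be the number of loops through exactly $2k$ points in the uniformly random meandric system of size $n$, so that $L_n=\sum_kL_{n,k}$.

\begin{theorem}\label{Tloops}
There are constants $\kappa$ and $\varsigma>0$ such that, as $n\to\infty$,
\[
\E L_n=\kappa n+O(n^{2/7}),\qquad \Var L_n=\varsigma^2n+O(n^{6/7}),
\]
and
\begin{equation}\label{clt}
\frac{L_n-\kappa n}{\varsigma\sqrt n}\overset{\mathrm d}{\longrightarrow}\mathrm N(0,1),
\end{equation}
with convergence of all moments. The Kolmogorov distance in \eqref{clt} is $O(n^{-1/7})$, and uniformly in $j\in\mathbb Z$,
\[
\P(L_n=j)=\frac1{\varsigma\sqrt{2\pi n}}
\Bigl(e^{-(j-\kappa n)^2/(2\varsigma^2n)}+O(n^{-1/7})\Bigr).
\]
Moreover, for every fixed $k$, the vector $(L_n,L_{n,1},\dots,L_{n,k})$, centred at its mean and divided by $\sqrt n$, converges in distribution to a (possibly degenerate) normal vector.
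\end{theorem}

We deduce this from a more general result. For a function $f:\mathbb N\to[-1,1]$, let
\[
J_f:=\sum_{B\in\pi^+\vee\pi^-}f(|B|).
\]
In particular, $f\equiv1$ gives $J:=|\pi^+\vee\pi^-|$.

\begin{theorem}\label{Tjoin}
Assume Condition \ref{Cond}.
\begin{itemize}
\item[(i)] There are $\mu_f\in\mathbb R$ and $\sigma_f\in[0,C]$, depending only on $f$ and $\bp^\pm$, such that $\E J_f=\mu_fN+O(N^{2/7})$ and
\[
\E e^{\ii t(J_f-\mu_fN)/\sqrt N}=e^{-\sigma_f^2t^2/2}+O(N^{-1/7}),
\qquad |t|\le\log N.
\]
\item[(ii)] Write $\mu$ and $\sigma$ for these constants when $f\equiv1$. Then $\sigma\ge c$, and uniformly in $j\in\mathbb Z$,
\begin{equation}\label{llt}
\P(J=j)=\frac1{\sigma\sqrt{2\pi N}}
\Bigl(e^{-(j-\mu N)^2/(2\sigma^2N)}+O(N^{-1/7})\Bigr).
\end{equation}
The distribution function of $(J-\mu N)/(\sigma\sqrt N)$ differs from that of $\mathrm N(0,1)$ by $O(N^{-1/7})$, uniformly. The same bound holds for each fixed moment.
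\end{itemize}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{Tloops} from Theorem \ref{Tjoin}]
Take $N=2n$ and $p_0^\pm=p_2^\pm=\frac12$. Then $\pi^\pm$ are uniform noncrossing pairings, and the blocks of their join are the loops. Hence $J=L_n$, and all claims but the last follow, with $\kappa=2\mu$ and $\varsigma^2=2\sigma^2$. Every linear combination of $L_n,L_{n,1},\dots,L_{n,k}$ is a multiple of some $J_f$. Thus the last claim follows from (i) and the Cram\'er--Wold device.
\end{proof}

\begin{remark}
The constant $\varsigma^2$ is obtained as a limit, and we do not know its value. We have no reason to believe that the error exponents are optimal. We also leave open the extension of Theorem \ref{Tjoin} to unbounded block sizes.
\end{remark}

\section{Components with stubs on both sides}\label{Smixed}

Call a component of $G(w)$ \emph{mixed} if it has both an upper and a lower stub. Let $M(w)$ be the number of mixed components, and let $\overline M(w)$ be the maximum of $M$ over all factors of $w$. A random word of length $\ell$ has on the order of $\ell^{1/2}$ stubs. We show that it has far fewer mixed components, beginning with a deterministic bound.

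\begin{lemma}\label{Lcut}
Let $w$ have length $\ell$. Let $t_0,\dots,t_k\in\{0,\dots,\ell\}$ be any sequence, not necessarily monotone, with $t_0=0$ and $t_k=\ell$. Put $I_j:=(\min(t_{j-1},t_j),\max(t_{j-1},t_j)]$. Then, for any signs $e_1,\dots,e_k$,
\[
M(w)\le\sum_{j=1}^ku^{e_j}(w[I_j]).
\]
\end{lemma}

\begin{proof}
Let $U^\pm$ be the set of positions that belong to an odd number of the intervals $I_j$ with $e_j=\pm$. Each position belongs to an odd number of the $I_j$ in total, so $U^+$ and $U^-$ partition $[\ell]$.

Consider a mixed component. If it has no upper stub in $U^+$ and no lower stub in $U^-$, then it meets both sets, and thus contains an arc between them. Hence, for some sign $e$, the component has either a stub of sign $e$ in $U^e$, or an arc of sign $e$ with exactly one end in $U^e$. In the first case the stub lies in some $I_j$ with $e_j=e$. In the second case the arc has exactly one end in some $I_j$ with $e_j=e$.

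By (W1), the component therefore contains a half-edge that is counted by $u^{e_j}(w[I_j])$ for some $j$. Different components contain different half-edges.
\end{proof}

We find a good sequence $(t_j)$ by comparison with Brownian motion. Let $B^+$ and $B^-$ be independent standard Brownian motions. The \emph{mated-CRT map} $\mathcal G_\ell$ is the graph on $[\ell]$ in which $i<j$ are adjacent if, for $B=B^+$ or $B=B^-$,
\begin{equation}\label{adj}
\max\Bigl(\min_{[i-1,i]}B,\ \min_{[j-1,j]}B\Bigr)\le\min_{[i,j-1]}B.
\end{equation}
(Independence of $B^+$ and $B^-$ corresponds to the parameter $\gamma=\sqrt2$ in the references.)

\begin{theorem}[\cite{GHS,GP}]\label{Tdiam}
There is a constant $\chi\le0.2817$ such that, for every $\eps>0$ and $q$,
\[
\P\bigl(\operatorname{diam}\mathcal G_\ell>\ell^{\chi+\eps}\bigr)=O(\ell^{-q}).
\]
\end{theorem}

The exponent $\chi$ and the tail bound are from \cite[Theorems 1.12 and 1.15]{GHS}. In \cite{GP} it is shown that $\chi=1/d$, where $d$ is the dimension of $\sqrt2$-Liouville quantum gravity; the bounds on $d$ recorded there give $2/d\le0.5634$.

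We also use Sakhanenko's strong approximation theorem \cite{Sakh}; see also \cite{Shao}. It says that for $q>2$, independent centred variables $\xi_1,\dots,\xi_\ell$ can be coupled with independent centred normal variables $\zeta_i$ having the same variances, in such a way that
\begin{equation}\label{sakh}
\E\max_{t\le\ell}\Bigl|\sum_{i\le t}(\xi_i-\zeta_i)\Bigr|^q\le C_q\sum_{i\le\ell}\E|\xi_i|^q.
\end{equation}

For the rest of the paper, let
\[
\theta:=0.282,\qquad\tau:=0.284.
\]
Thus $\max(\chi,\frac14)<\theta<\tau<\frac27$.

\begin{lemma}\label{Lmixed}
If $w$ is a random word of length $\ell$, then $\P(\overline M(w)>\ell^\theta)=O(\ell^{-q})$ for every $q$. In particular, $\norm{\overline M(w)}_q=O(\ell^\theta)$.
\end{lemma}

\begin{proof}
There are at most $\ell^2$ factors, and those of length at most $\ell^\theta$ may be ignored. It thus suffices to prove the tail bound with $M$ instead of $\overline M$.

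Choose $\eps$ with $\chi+2\eps<\theta$, and let $s_\pm^2$ be the variance of $\bp^\pm$. Apply \eqref{sakh}, with a sufficiently large exponent, independently for the two signs. We obtain a coupling such that, outside an event of probability $O(\ell^{-q})$, the following hold:
\begin{itemize}
\item $|S_t^\pm-s_\pm B_t^\pm|\le\ell^\eps$ for $t=0,\dots,\ell$;
\item $B^\pm$ oscillates by at most $\ell^\eps$ on each $[t-1,t]$, $t\in[\ell]$;
\item $\operatorname{diam}\mathcal G_\ell\le\ell^{\chi+\eps}$.
\end{itemize}

Suppose that \eqref{adj} holds for $B=B^e$. Then
\[
\min_{[i,j]}B=\min_{[j-1,j]}B\ge B_j-\ell^\eps,
\qquad
B_i\le\min_{[i-1,i]}B+\ell^\eps\le B_{j-1}+\ell^\eps\le B_j+2\ell^\eps.
\]
Hence $B_i+B_j-2\min_{[i,j]}B\le4\ell^\eps$, and \eqref{u} gives $u^e(w(i,j])\le C\ell^\eps$.

Now let $t_1=1,t_2,\dots,t_k=\ell$ be a shortest path in $\mathcal G_\ell$, and give each step a sign for which \eqref{adj} holds. The initial step from $t_0=0$ to $t_1$ costs at most $D$. Lemma \ref{Lcut} yields $M(w)\le D+C\ell^{\chi+2\eps}$, which is at most $\ell^\theta$ for large $\ell$.
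\end{proof}

\section{Joining two words}\label{Sseam}

Fix $f:\mathbb N\to[-1,1]$, and give a component with $k$ vertices the \emph{weight} $f(k)$. Let $X(w)$ be the total weight of the closed components of $G(w)$. If $w$ is balanced, let $J_f(w)$ be the total weight of the components of $\widehat G(w)$. The aim of this section is the following result.

\begin{theorem}\label{Tadd}
There are $\beta^+,\beta^-\in[-1,1]$, depending only on $f$ and $\bp^\pm$, such that
\begin{equation}\label{Z}
Z(w):=X(w)+\tfrac12\beta^+u^+(w)+\tfrac12\beta^-u^-(w)
\end{equation}
has the following properties, for every $q$.
\begin{itemize}
\item[(i)] If $v$ and $w$ are independent random words of given lengths with sum $\ell$, then
$\norm{Z(vw)-Z(v)-Z(w)}_q=O(\ell^\tau)$.
\item[(ii)] $\norm{J_f-Z}_q^*=O(N^\tau)$.
\end{itemize}
\end{theorem}

\subsection{Seams}

We treat the upper arcs; the lower ones are treated in the same way, with the signs interchanged. Say that two words $v$ and $w$ \emph{fit} if all upper stubs of $v$ point to the right, all upper stubs of $w$ point to the left, and $u^+(v)=u^+(w)$. In this case, let $H(v,w)$ be obtained from the disjoint union of $G(v)$ and $G(w)$ by joining the upper stubs as in (W3). The lower stubs are left unjoined.

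We call the set of new arcs the \emph{seam}. Let $W(v,w)$ be the total weight of the closed components of $H(v,w)$ that contain an arc of the seam.

\begin{lemma}\label{Lseam}
Suppose that $H(v,w)$ is enlarged to a graph $\Gamma$ by adding new vertices with their half-edges, and joining some pairs of unjoined half-edges. Then every closed component of $H(v,w)$ is a closed component of $\Gamma$. At most $M(v)+M(w)$ other components of $\Gamma$ contain an arc of the seam.
\end{lemma}

\begin{proof}
The first claim is clear. Any other component of $\Gamma$ that contains a seam arc includes a component of $H(v,w)$ with both a seam arc and a stub. This stub is a lower one. Its component in $G(v)$ or $G(w)$ must be incident to a seam arc, and is therefore mixed.
\end{proof}

Now let $(w_i)_{i\in\mathbb Z}$ be a doubly infinite random word. Define the backward walk $\widetilde S_t:=\sum_{i=0}^{t-1}(d_{-i}^+-1)$. Let $0=x_0<x_1<\cdots$ be its strict ascending ladder epochs, and put $h_k:=\widetilde S_{x_k}$. Thus $1\le h_k-h_{k-1}\le D$. Let $y_k$ be the first time that the forward walk $S^+$ hits $-h_k$. For $0\le a\le b$, define
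\[
v_{ab}:=w(-x_b,-x_a],\qquad w_{ab}:=w(y_a,y_b].
\]
By (W2), these two words fit, with a seam of $h_b-h_a$ arcs. Write $W_{ab}:=W(v_{ab},w_{ab})$, and note that $|W_{ab}|\le h_b-h_a$.

We call $(v_{k-1,k},w_{k-1,k})$ the $k$th \emph{layer}. By the strong Markov property, the layers are independent and identically distributed. Furthermore, $W_{ab}$ is a function of the layers $a+1,\dots,b$. Their lengths satisfy
\begin{equation}\label{tail}
\P\bigl(\max(x_k,y_k)>m\bigr)\le Ckm^{-1/2},\qquad k,m\ge1.
\end{equation}
Indeed, $x_k$ and $y_k$ are at most the first times that $\widetilde S$ and $-S^+$, respectively, reach $[Dk,\infty)$. Stop either walk when it leaves $(-\sqrt m,Dk)$. By optional stopping, it leaves at the lower end with probability $O(k/\sqrt m)$, and the stopping time has mean $O(k\sqrt m)$. Markov's inequality now gives \eqref{tail}.

\begin{lemma}\label{Lbeta}
There is $\beta^+\in[-1,1]$ such that $Y_k:=W_{0k}-\beta^+h_k$ satisfies, for every $q$ and $\eps$,
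\[
\Bigl\lVert\max_{k:\,x_k+y_k\le\ell}|Y_k|\Bigr\rVert_q=O(\ell^{\theta+\eps}).
\]
\end{lemma}

\begin{proof}
For $a<b<e$, let $\Delta:=W_{ae}-W_{ab}-W_{be}$. The graph $H(v_{ae},w_{ae})$ is an enlargement of each of the two disjoint graphs $H(v_{ab},w_{ab})$ and $H(v_{be},w_{be})$. Its seam is the union of their seams. Thus Lemma \ref{Lseam} gives
\begin{equation}\label{Delta}
|\Delta|\le M(v_{ab})+M(w_{ab})+M(v_{be})+M(w_{be}).
\end{equation}

To estimate the tail of $\Delta$, we may assume $a=0$. Given $z\ge4$, let $m:=\lfloor(z/4)^{1/\theta}\rfloor$. If $x_e,y_e\le m$, then the four words in \eqref{Delta} are factors of $w(-m,0]$ or $w(0,m]$. Hence \eqref{tail} and Lemma \ref{Lmixed} yield
\begin{equation}\label{Dtail}
\P(|\Delta|>z)\le C(e-a)z^{-\alpha},\qquad \alpha:=\frac1{2\theta}\in(1,2).
\end{equation}
This bound is trivial for $0<z<4$.

Integrating \eqref{Dtail}, we find $\E|\Delta|\le C(e-a)^{2\theta}$. By Lemma \ref{Lseq}, there is a number $\beta_0$ such that $\E W_{0k}=\beta_0k+O(k^{2\theta})$. Put $\beta^+:=\beta_0/\E h_1$. Then $|\beta^+|\le1$ and
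\begin{equation}\label{EY}
\E Y_k=O(k^{2\theta}).
\end{equation}

The maximum in the lemma is at most $2\ell$, since $|Y_k|\le2h_k\le2y_k$. We may therefore ignore events whose probabilities decay faster than every power of $\ell$. By Hoeffding's inequality and $h_k\ge k$, we may thus restrict the maximum to $k\le\ell^{1/2+\eps}$. By Lemma \ref{Lmixed}, we may also assume that
\begin{equation}\label{good}
\overline M(w(-\ell,0])\le\ell^\theta,\qquad \overline M(w(0,\ell])\le\ell^\theta.
\end{equation}

Fix $k\le\ell^{1/2+\eps}$ and halve the interval $[k]$ of layers. This expresses $Y_k$ as
\begin{equation}\label{bottom}
\sum_{j=1}^k\bigl(W_{j-1,j}-\beta^+(h_j-h_{j-1})\bigr)
\end{equation}
plus one term $\Delta$ for each interval that is split. Put $z_0:=4\ell^\theta$. Let $Y_k'$ be the same sum with every $\Delta$ replaced by $\Delta':=\Delta\mathbf 1\{|\Delta|\le z_0\}$. If \eqref{good} holds and $x_k+y_k\le\ell$, then $Y_k'=Y_k$ by \eqref{Delta}. It remains to estimate $Y_k'$, which we do without any conditioning.

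The terms in \eqref{bottom} are independent and bounded, so their centred sum has $L^q$ norm $O(\sqrt k)=O(\ell^{\theta+\eps})$. Within one generation, the terms $\Delta$ are independent, and their intervals have total length at most $k$. Since $kz_0^{-\alpha}\le\ell^\eps$, it follows from \eqref{Dtail} that the sums over one generation satisfy
\[
\sum\E|\Delta-\Delta'|\le Cz_0\ell^\eps,
\qquad
\sum\E|\Delta'|^q\le Cz_0^q\ell^\eps\quad(q\ge2).
\]
Hence \eqref{ros} gives $\norm{\sum\Delta'-\sum\E\Delta}_q\le Cz_0\ell^\eps$.

Summing over the $O(\log\ell)$ generations and using \eqref{EY}, we obtain $\norm{Y_k'}_q=O(\ell^{\theta+2\eps})$. Taking the maximum over $k\le\ell$ costs at most a factor $\ell^{1/q}$. The result follows, since $q$ and $\eps$ are arbitrary.
\end{proof}

\subsection{Proof of Theorem \ref{Tadd}}

Let $\beta^+$ be given by Lemma \ref{Lbeta}, and let $\beta^-$ be its analogue for lower arcs. We use superscripts $\pm$ to distinguish the two constructions.

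(i): Realize the two words as $w(-\ell_1,0]$ and $w(0,\ell_2]$. Let $r^\pm$ be the numbers of new upper and lower arcs in their concatenation. Let $\Xi$ be the total weight of the closed components of the concatenation that contain a new arc. Each new arc uses two stubs, so the difference in (i) equals
\begin{equation}\label{diff}
\Xi-\beta^+r^+-\beta^-r^-.
\end{equation}

Let $k^+$ be the largest $k$ such that $x_k^+\le\ell_1$ and $y_k^+\le\ell_2$. By (W2) and (W3),
\[
h^+_{k^+}\le r^+<h^+_{k^++1}\le h^+_{k^+}+D.
\]
Thus all but at most $D$ of the new upper arcs belong to the seam of the first $k^+$ layers. Define $k^-$ similarly.

The components counted by $W^+_{0k^+}$ contain no new lower arc, so they are distinct from those counted by $W^-_{0k^-}$. By Lemma \ref{Lseam}, all of them contribute to $\Xi$. The same lemma shows that the number of other components contributing to $\Xi$ is at most $4\overline M+2D$, where $\overline M:=\overline M(w(-\ell_1,\ell_2])$. Hence the absolute value of \eqref{diff} is at most
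\[
|Y^+_{k^+}|+|Y^-_{k^-}|+4\overline M+4D.
\]
Now (i) follows from Lemmas \ref{Lmixed} and \ref{Lbeta}.

(ii): Let $w$ be a balanced word of length $N$. The numbers of arcs added when we pass from $G(w)$ to $\widehat G(w)$ are $r^\pm:=u^\pm(w)/2$. Let $v'$ be the prefix of $w$ that ends at the first minimum of $S^+$, and let $v$ be the suffix that follows the last minimum of $S^+$. These factors are disjoint, and $v$ and $v'$ fit. Moreover, $\widehat G(w)$ is an enlargement of $H(v,v')$, whose seam consists of all the added upper arcs.

Put $\widehat Y^+:=W(v,v')-\beta^+r^+$, and define $\widehat Y^-$ similarly. As in (i), Lemma \ref{Lseam} gives
\begin{equation}\label{JZ}
|J_f(w)-Z(w)|\le|\widehat Y^+|+|\widehat Y^-|+4\overline M(w).
\end{equation}

Set $\widehat Y^\pm:=0$ for unbalanced words, and let $w$ be random. Consider a possible value $(a,a')$ of $(v,v')$ with $r^+\ge1$. The backward walk along $a$ ends at a strict ladder epoch, say the $k$th, at height $r^+$. The forward walk along $a'$ ends when it first hits $-r^+$. Since $a$ and $a'$ have total length at most $N$,
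\begin{align*}
\P\bigl(w\text{ is balanced},\ (v,v')=(a,a')\bigr)
&\le\P(w\text{ begins with $a'$ and ends with }a)\\
&=\P\bigl((v_{0k},w_{0k})=(a,a')\bigr).
\end{align*}
Summing over $(a,a')$, we obtain
\[
\E|\widehat Y^+|^q\le\sum_{k=1}^N\E\bigl[|Y_k|^q\mathbf 1\{x_k+y_k\le N\}\bigr]
=O\bigl(N^{1+q(\theta+\eps)}\bigr).
\]
The same holds for $\widehat Y^-$. Since $q$ is arbitrary, every term on the right of \eqref{JZ} has $L^q$ norm $O(N^{\theta+2\eps})$ for all $q$. Thus (ii) follows from \eqref{transfer}, because $\theta<\tau$.
\qed

\section{The central and local limit theorems}\label{Sproof}

We need one more estimate, for the characteristic function of $J$ away from the origin. It comes from a conditionally binomial part of $J$, as in \cite{CD} and \cite[Section 3.3]{BHJ}. For the use of such a part in local limit theorems, see also \cite{PP}.

\begin{lemma}\label{Lbin}
For $|t|\le\pi$, we have $|\E^*e^{\ii tJ}|\le e^{-cNt^2}+Ce^{-cN}$.
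\end{lemma}

\begin{proof}
By Condition \ref{Cond}, there are $a,b\ge2$ with $p_a^+,p_b^->0$. Let $m:=ab$. Let $g_0$ be the word of length $2m$ without stubs whose upper blocks are consecutive intervals of length $a$, and whose lower blocks are consecutive intervals of length $b$. The positions $m$ and $m+1$ lie in different components.

Obtain another word $g_1$ without stubs by replacing the upper blocks $\{m-a+1,\dots,m\}$ and $\{m+1,\dots,m+a\}$ by
\[
\{m-a+1,\dots,m-1\}\cup\{m+a\}
\qquad\text{and}\qquad
\{m,\dots,m+a-1\}.
\]
These two blocks are connected to each other, since $m-1$ and $m$ lie in the same lower block. Hence the change merges exactly two components. Note also that $V(g_0)=V(g_1)$.

Fix $\lfloor N/(2m)\rfloor$ disjoint intervals of length $2m$ in $[N]$. Let $Q$ be the number of them on which $w$ equals $g_0$ or $g_1$. Under $\P$, $Q$ is binomial with success probability at least $c$. By a Chernoff bound and $\P(V=\E V)\ge cN^{-\nu/2}$, we have $\P^*(Q<cN)\le Ce^{-cN}$.

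Condition on the positions of these $Q$ intervals and on all letters outside them. Under $\P^*$, the $2^Q$ choices between $g_0$ and $g_1$ are equally likely. Since $g_0$ and $g_1$ have no stubs, the choices do not affect any other arc. Thus $J$ is conditionally a constant plus a $\operatorname{Bi}(Q,\frac12)$ variable. Consequently $|\E^*e^{\ii tJ}|\le\E^*|\cos(t/2)|^Q$, and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tjoin}]
By Lemma \ref{Lcyc}, we may study $J_f(w)$ under $\P^*$. Theorem \ref{Tadd}(i) shows that Theorem \ref{Tapp} applies to the function $Z$ in \eqref{Z}. By Theorem \ref{Tadd}(ii), and since $\tau-\frac12<-\frac3{20}$, the conclusions \eqref{a1}--\eqref{a3} hold for $J_f$ too. This proves (i), because $\tau<\frac27$ and $\frac3{20}>\frac17$.

For (ii), let $\xi:=(J-\mu N)/\sqrt N$ and $\varphi(t):=\E^*e^{\ii t\xi}$. Multiplying both block statistics by the same integer does not change $\bp^\pm$ or $\sigma$. Let this integer tend to infinity, and compare \eqref{a3} with Lemma \ref{Lbin}. We obtain $e^{-\sigma^2/2}\le e^{-c}$, so $\sigma$ is bounded below as claimed.

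By Fourier inversion, for every $j\in\mathbb Z$,
\[
\Bigl|\sqrt N\,\P^*(J=j)-\frac{e^{-(j-\mu N)^2/(2\sigma^2N)}}{\sigma\sqrt{2\pi}}\Bigr|
\le\frac1{2\pi}\int_{-\infty}^\infty
\Bigl|\varphi(t)\mathbf 1\{|t|\le\pi\sqrt N\}-e^{-\sigma^2t^2/2}\Bigr|\,dt.
\]
The range $|t|>\log N$ contributes $O(N^{-1})$, by Lemma \ref{Lbin} and $\sigma\ge c$. The remaining range contributes $O(N^{-3/20+2\eps})$, by \eqref{a3}. This proves \eqref{llt}, with the smaller error term $O(N^{-3/20+2\eps})$.

Finally, fix an integer $r\ge0$. By \eqref{a2} with a large $q$,
\[
\E^*\bigl[|\xi|^r\mathbf 1\{|\xi|>N^{2\eps}\}\bigr]=O(N^{-1}),
\]
and the same holds for the normal distribution. Sum the local estimate over $|j-\mu N|\le N^{1/2+2\eps}$, and compare the resulting Riemann sum with the Gaussian integral. This gives the $r$th moment of $\xi$ with an error $O(N^{-3/20+(2r+4)\eps})$. Partial sums with $r=0$ give the distribution function in the same way. These errors are $O(N^{-1/7})$ when $\eps$ is small enough.
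\end{proof}

\section{Application to distances between noncrossing partitions}\label{Sapp}

Order the noncrossing partitions of $[N]$ by refinement, and let $d_H$ be the graph distance in the Hasse diagram. Doubling each point and tracing the boundaries of the blocks gives a bijection from these partitions onto the noncrossing pairings of $[2N]$. Two partitions $\pi$ and $\rho$ thus define a meandric system. It is known that $d_H(\pi,\rho)$ equals $N$ minus the number of its loops; see \cite{GNP}.

The loops are the boundary curves of a neighbourhood of a plane bipartite graph. The vertices of this graph are the blocks of $\pi$ and $\rho$, and it has one edge for each element of $[N]$. By Euler's formula, there are $N-|\pi|-|\rho|+2|\pi\vee\rho|$ loops. Hence
\[
d_H(\pi,\rho)=|\pi|+|\rho|-2|\pi\vee\rho|.
\]
Theorems \ref{Tloops} and \ref{Tjoin} now give the following.

\begin{corollary}
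\leavevmode
\begin{itemize}
\item[(i)] If $\pi$ and $\rho$ are independent uniformly random noncrossing partitions of $[N]$, then
\[
\frac{d_H(\pi,\rho)-(1-\kappa)N}{\varsigma\sqrt N}\overset{\mathrm d}{\longrightarrow}\mathrm N(0,1).
\]
\item[(ii)] If $\pi^\pm$ have given block statistics satisfying Condition \ref{Cond}, and $\sigma$ is as in Theorem \ref{Tjoin}, then
\[
\frac{d_H(\pi^+,\pi^-)-\E d_H(\pi^+,\pi^-)}{2\sigma\sqrt N}\overset{\mathrm d}{\longrightarrow}\mathrm N(0,1).
\]
\end{itemize}
Both limits are as $N\to\infty$. They hold with convergence of all moments and with Kolmogorov distance $O(N^{-1/7})$.
\end{corollary}

\appendix
\section{Almost additive functions and drawing without replacement}\label{App}

We begin with a standard fact in the spirit of de Bruijn and Erd\H os \cite{dBE}, and include the short proof.

\begin{lemma}\label{Lseq}
Let $0<\lambda<1$, and suppose that $|g(a+b)-g(a)-g(b)|\le A(a+b)^\lambda$ for all integers $a,b\ge1$. Then there is a number $\gamma$ such that $|g(\ell)-\gamma\ell|\le C_\lambda A\ell^\lambda$ for all $\ell\ge1$.
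\end{lemma}

\begin{proof}
Halving $[k]$ shows that
\[
|g(k\ell)-kg(\ell)|\le A\sum_{2^j<k}2^j(2k\ell/2^j)^\lambda\le C_\lambda Ak\ell^\lambda.
\]
Combining this with the same bound with $k$ and $\ell$ interchanged, we obtain
\[
|g(k)/k-g(\ell)/\ell|\le C_\lambda A(k^{\lambda-1}+\ell^{\lambda-1}).
\]
Hence $g(k)/k$ has a limit $\gamma$, and the bound follows by letting $k\to\infty$.
\end{proof}

We keep the notation of Section \ref{SSiid}, and $\tau=0.284$.

\begin{theorem}\label{Tapp}
Assume Condition \ref{Cond}. Let $Z$ be a real function of words that is $O(1)$ on single letters of positive probability. Suppose that, for every $q$,
\begin{equation}\label{hyp}
\norm{Z(vw)-Z(v)-Z(w)}_q=O(\ell^\tau)
\end{equation}
whenever $v$ and $w$ are independent random words of given lengths with sum $\ell$. Then there are $\mu=O(1)$ and $\sigma\in[0,C]$, depending only on $Z$ and $\bp^\pm$, such that for every $q$ and $\eps$,
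\begin{align}
\E^*Z&=\mu N+O(N^{\tau+\eps}),\label{a1}\\
\norm{Z-\mu N}_q^*&=O(N^{1/2+\eps}),\label{a2}\\
\E^*e^{\ii t(Z-\mu N)/\sqrt N}&=e^{-\sigma^2t^2/2}+O(N^{-3/20+\eps}),
\qquad|t|\le\log N.\label{a3}
\end{align}
The implicit constants depend on $Z$ only through those in the assumptions.
\end{theorem}

\begin{proof}
We may assume that $N$ is large. For a random word $w$, write $Z(I):=Z(w[I])$ and $V(I):=V(w[I])$. A bar denotes centring under $\P$. If $I$ is split into $I'$ and $I''$, let $R_I:=Z(I)-Z(I')-Z(I'')$.

\emph{Step 1: independent letters.}
By \eqref{hyp} and Lemma \ref{Lseq}, there is $\mu=O(1)$ such that
\begin{equation}\label{mean}
\E Z([\ell])=\mu\ell+O(\ell^\tau).
\end{equation}
Halve $[\ell]$. The terms $R_I$ in one generation are independent, so \eqref{ros} gives
\begin{equation}\label{gen}
\Bigl\lVert\sum_{I\text{ split in generation }j}\overline R_I\Bigr\rVert_q\le C2^{j/2}(\ell/2^j)^\tau.
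\end{equation}
These bounds increase geometrically in $j$, since $\tau<\frac12$. Summing them and adding the contribution of the singletons, we obtain
\begin{equation}\label{mom}
\norm{\overline Z([\ell])}_q=O(\sqrt\ell).
\end{equation}
Together with \eqref{mean} and \eqref{transfer}, this proves \eqref{a2}.

By \eqref{hyp}, \eqref{mom} and the Cauchy--Schwarz inequality, Lemma \ref{Lseq} applies with $\lambda=\frac12+\tau$ to the variance of $Z([\ell])$ and to its covariances with $V([\ell])$. Thus, for some bounded $\gamma_0\in\mathbb R$ and $\gamma\in\mathbb R^\nu$,
\begin{align*}
\Var Z([\ell])&=\gamma_0\ell+O(\ell^{1/2+\tau}),\\
\Cov\bigl(Z([\ell]),V([\ell])\bigr)&=\gamma\ell+O(\ell^{1/2+\tau}).
\end{align*}

Let $\Sigma$ be the covariance matrix of $V(w_1)$. We have
\begin{equation}\label{letter}
s\cdot\Sigma s\ge c|s|^2\quad(s\in\mathbb R^\nu),
\qquad
|\E e^{\ii s\cdot V(w_1)}|\le e^{-c|s|^2}\quad(s\in[-\pi,\pi]^\nu).
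\end{equation}
Indeed, the two signs are independent. For each sign, with $s_0:=0$, the variance is at least $p_0\sum_kp_ks_k^2$, and the squared modulus of the characteristic function is at most $1-2p_0\sum_kp_k(1-\cos s_k)$.

Define
\[
\widetilde Z(I):=\overline Z(I)-(\Sigma^{-1}\gamma)\cdot\overline V(I),
\qquad
\sigma^2:=\gamma_0-\gamma\cdot\Sigma^{-1}\gamma.
\]
The vector $(\widetilde Z(I),\overline V(I))$ has mean zero, $L^3$ norm $O(|I|^{1/2})$, and covariance matrix
\begin{equation}\label{cov}
|I|\begin{pmatrix}\sigma^2&0\\0&\Sigma\end{pmatrix}+O(|I|^{1/2+\tau}).
\end{equation}
In particular, $0\le\sigma^2\le C$.

\emph{Step 2: the conditional mean.}
Under $\P^*$, each coordinate of $w[I]$ is drawn without replacement from an urn with $N$ balls of at most $D+1$ colours. Under $\P$, it is drawn from the same urn with replacement. By \cite[Theorem 4]{DF}, the total variation distance between these two samples is at most $2(D+1)|I|/N$.

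Hence the two versions of $w[I]$ can be coupled so that they differ with probability $O(|I|/N)$. H\"older's inequality, \eqref{hyp} and \eqref{transfer} give, for large $q$,
\[
|\E^*R_I-\E R_I|
\le C\bigl(\norm{R_I}_q^*+\norm{R_I}_q\bigr)\Bigl(\frac{|I|}N\Bigr)^{1-1/q}
\le CN^{\tau+\eps}\frac{|I|}N.
\]
Now halve $[N]$. There are $O(\log N)$ generations, and the lengths in each of them add up to at most $N$. A single letter has the same distribution under $\P$ and $\P^*$. Thus \eqref{a1} follows from \eqref{mean}.

\emph{Step 3: reduction to independent summands.}
Let $k$ be a power of 2 with $N^{3/10}\le k<2N^{3/10}$. Let $I_1,\dots,I_k$ be the intervals in generation $\log_2k$ when $[N]$ is halved. Put $T:=\sum_j\widetilde Z(I_j)$.

Under $\P^*$ we have $\sum_j\overline V(I_j)=0$, and thus $T=\sum_j\overline Z(I_j)$. By \eqref{mean}, \eqref{gen} and \eqref{transfer},
\begin{equation}\label{ZT}
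\norm{Z-\mu N-T}_q^*\le CN^\eps\sqrt k\,(N/k)^\tau=O(N^{1/2-3/20+\eps}),
\end{equation}
where we used $\tau<\frac27$. It therefore suffices to prove \eqref{a3} with $T$ in place of $Z-\mu N$.

\emph{Step 4: Fourier inversion.}
We use the conditioning method of \cite{ER}, as in \cite[Appendix A]{BHJ}. Let
\[
\varphi_j(t,s):=\E\exp\Bigl(\ii\bigl(t\widetilde Z(I_j)+s\cdot\overline V(I_j)\bigr)/\sqrt N\Bigr).
\]
Since $\overline V([N])$ is an integer vector,
\begin{equation}\label{bart}
\E\bigl[e^{\ii tT/\sqrt N}\mathbf 1\{\overline V([N])=0\}\bigr]
=(2\pi\sqrt N)^{-\nu}\int_{[-\pi\sqrt N,\pi\sqrt N]^\nu}\prod_{j=1}^k\varphi_j(t,s)\,ds.
\end{equation}
Let $|t|\le\log N$, and let $c_1$ be a small constant. We consider three ranges of $s$.

If $|s|\le\log^2N$, then Taylor's formula and \eqref{cov} give
\[
\varphi_j(t,s)=1-\frac{|I_j|}{2N}\bigl(\sigma^2t^2+s\cdot\Sigma s\bigr)
+O\Bigl(\frac{\log^6N}k\bigl((N/k)^{\tau-1/2}+k^{-1/2}\bigr)\Bigr).
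\]
Both $(N/k)^{\tau-1/2}$ and $k^{-1/2}$ are $O(N^{-3/20})$. Hence
\[
\prod_{j=1}^k\varphi_j(t,s)=e^{-(\sigma^2t^2+s\cdot\Sigma s)/2}\bigl(1+O(N^{-3/20+\eps})\bigr).
\]

If $\log^2N<|s|\le c_1\sqrt k$, then $|t|\le|s|/\log N$. By \eqref{letter}, the variable $(t\widetilde Z(I_j)+s\cdot\overline V(I_j))/\sqrt N$ has variance between $c|s|^2/k$ and $C|s|^2/k$. Its third absolute moment is $O(|s|^3k^{-3/2})$. For small enough $c_1$, we thus have $|\varphi_j(t,s)|\le1-c|s|^2/k$. The product then has modulus at most $e^{-c|s|^2}$.

If $|s|>c_1\sqrt k$, then \eqref{letter} gives
\[
|\varphi_j(t,s)|\le|\varphi_j(0,s)|+\frac{|t|\,\E|\widetilde Z(I_j)|}{\sqrt N}
\le e^{-c|s|^2/k}+\frac{C\log N}{\sqrt k}\le1-c.
\]
The product then has modulus at most $e^{-ck}$.

Consequently, the integral in \eqref{bart} equals
\[
\bigl(e^{-\sigma^2t^2/2}+O(N^{-3/20+\eps})\bigr)\int_{\mathbb R^\nu}e^{-s\cdot\Sigma s/2}\,ds.
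\]
Dividing \eqref{bart} by the same identity for $t=0$, we obtain
\[
\E^*e^{\ii tT/\sqrt N}=e^{-\sigma^2t^2/2}+O(N^{-3/20+\eps}).
\]
Together with \eqref{ZT}, this proves \eqref{a3}.
\end{proof}

\end{document}
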